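\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Tail}{Tail}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\begin{document}

\title[Sharp regularity for nonlocal equations]{Sharp H\"older and Lipschitz regularity for nonlocal equations with general growth in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fang and Zhang proved that weak solutions of the nonlocal $G$-Laplace equation in the Heisenberg group are H\"older continuous with a small exponent, assuming $1<p\le tG'(t)/G(t)\le q$. Under the same hypothesis we prove their estimate with the exponent $\min\{1,sq/(q-1)\}$ (with every smaller exponent if $sq=q-1$), and we show that this exponent is optimal when $p<q$. If $G'$ satisfies Lieberman's condition, we prove for every $s\in(0,1)$ that solutions are locally Lipschitz, even in the Euclidean sense. The proofs also apply in $\mathbb R^n$, where they show that fractional $p$-harmonic functions are locally Lipschitz for all $s$ and $p$.
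\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain of the Heisenberg group $\Hn$, let $d$ be the gauge distance, and let $Q=2n+2$ and $s\in(0,1)$. We ask how regular the weak solutions of
\begin{equation}\label{main}
\mathrm{P.V.}\int_{\Hn}g\Big(\frac{u(x)-u(y)}{d(x,y)^s}\Big)\frac{dy}{d(x,y)^{Q+s}}=0\quad\text{in }\Omega
\end{equation}
are. The function $g$ is odd, continuous and strictly increasing, and
\begin{equation}\label{pq}
1<p\le\frac{tg(t)}{G(t)}\le q<\infty\quad\text{for }t>0,\qquad G(t):=\int_0^tg .
\end{equation}

For $g(t)=t^{p-1}$, H\"older continuity is due to Manfredini, Palatucci, Piccinini and Polidoro \cite{MPPP}. Fang and Zhang \cite{FZ} treated every $g$ satisfying \eqref{pq}. With
\[
\Tail(u;x_0,R):=\int_{\Hn\setminus B_R(x_0)}g\Big(\frac{|u(y)|}{d(x_0,y)^s}\Big)\frac{dy}{d(x_0,y)^{Q+s}},
\]
they proved that, for $B_R(x_0)\Subset\Omega$ and $0<r\le R$,
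\begin{equation}\label{osc}
\osc_{B_r(x_0)}u\le C\Big(\frac rR\Big)^\alpha\Big[\sup_{B_R(x_0)}|u|+R^sg^{-1}\big(R^s\Tail(u;x_0,R)\big)\Big].
\end{equation}
Their $\alpha$ is a small number produced by De Giorgi's method. The same holds for the parabolic results of \cite{Kar}, and we know of no explicit exponent in $\Hn$ for nonlinear equations of this type. For the local counterpart of \eqref{main}, the horizontal gradient is H\"older continuous \cite{MZ,Muk}.

In $\mathbb R^n$, the analogue of \eqref{osc} was obtained by Byun, Kim and Ok \cite{BKO}, and much more is known for the fractional $p$-Laplacian. Every exponent below $\min\{1,sp/(p-1)\}$ is admissible \cite{BLS,GL}, and Biswas and Topp \cite{BT} reached this endpoint for $sp\ne p-1$. For the homogeneous equation with $p>2$, B\"ogelein et al.\ \cite{BDLMS} obtained every exponent below $\min\{1,sp/(p-2)\}$. Biswas and Sen \cite{BS} proved Lipschitz continuity for $sp>p-2$, and the gradient is H\"older continuous in parts of that range \cite{GJS,Zh}. To our knowledge, Lipschitz continuity has remained open for $sp\le p-2$.

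Our first result improves \cite[Theorem 1.2]{FZ} with no further hypothesis.

\begin{theorem}[Sharp H\"older continuity]\label{A}
Assume \eqref{pq}. Let $\alpha=\min\{1,sq/(q-1)\}$ if $sq\ne q-1$, and let $\alpha\in(0,1)$ be arbitrary if $sq=q-1$. Then every weak solution of \eqref{main} satisfies \eqref{osc} with $C=C(n,p,q,s,\alpha)$.
\end{theorem}

The restriction on the exponent disappears under the condition of Lieberman \cite{Lie}: $g$ is locally Lipschitz on $(0,\infty)$ and
\begin{equation}\label{Lie}
p-1\le\frac{tg'(t)}{g(t)}\le q-1\quad\text{for a.e. }t>0 .
\end{equation}
This implies \eqref{pq}. The model cases $t^{p-1}$, $t^{p-1}\ln(e+t)$ and $t^{p-1}+t^{q-1}$ all satisfy a condition of this form. We write $\|\cdot\|$ for the Euclidean norm of $\mathbb R^{2n+1}$ and $\delta_R$ for the group dilations.

\begin{theorem}[Lipschitz continuity]\label{B}
Assume \eqref{Lie} and let $s\in(0,1)$ be arbitrary. Every weak solution $u$ of \eqref{main} is locally Lipschitz in $\Omega$ for the Euclidean distance, hence also for $d$. More precisely, let $B_R(x_0)\Subset\Omega$ and $M=\sup_{B_R(x_0)}|u|$, and let $\Theta\ge2M$ satisfy
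\begin{equation}\label{Theta}
\Tail(u\one_{\{|u|>\Theta\}};x_0,R)\le\Tail(u\one_{\{2M<|u|\le\Theta\}};x_0,R).
\end{equation}
Then
\[
|u(x_0\delta_Rx)-u(x_0\delta_Ry)|\le C(n,p,q,s)\,\Theta\,\|x-y\|\quad\text{for }x,y\in B_{1/4}(0).
\]
\end{theorem}

A finite $\Theta$ always exists by dominated convergence, and $\Theta=2\|u\|_{L^\infty(\Hn)}$ will do for bounded $u$. The theorem bounds the vertical derivative as well, although it has order two in the geometry of $\Hn$.

If $p=q$, then $g$ is a power and Theorem \ref{B} applies. If $p<q$, the exponent in Theorem \ref{A} cannot be raised, and \eqref{Lie} cannot be weakened to \eqref{pq} in Theorem \ref{B}.

\begin{theorem}[Optimality]\label{C}
Let $1<p<q$ and $sq<q-1$. There is a $g\in C^\infty(0,\infty)$ satisfying \eqref{pq} for which:
\begin{itemize}
\item[(a)] if $\alpha>sq/(q-1)$, no constant $C$ makes \eqref{osc} true for all bounded weak solutions;
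\item[(b)] some weak solution in $B_1(0)$ is not Lipschitz for $d$ in any neighbourhood of $0$.
\end{itemize}
\end{theorem}

Thus the supremum of the exponents in \eqref{osc} is $\min\{1,sq/(q-1)\}$ whenever $p<q$. We do not decide whether it is attained under \eqref{pq} alone on the borderline $sq=q-1$. The logarithmic moduli found by Xiao \cite{Xi} for bounded right-hand sides suggest that it is not.

\begin{corollary}\label{D}
Theorems \ref{A} and \ref{B} also hold in $\mathbb R^n$, $n\ge2$, with $Q=n$. In particular, fractional $p$-harmonic functions are locally Lipschitz for all $s\in(0,1)$ and $p\in(1,\infty)$.
\end{corollary}

Both regularity proofs maximize a difference quotient with a strictly concave modulus. This idea is due to Ishii and Lions \cite{IL} and was developed for nonlocal equations in \cite{BCI,BT,BS}. We use no viscosity solutions, however. Instead we test the difference of the equations for $u$ and a translate of $u$ with functions of the increment, and move the translation onto the kernel at long range, as in \cite{BL,BLS}. Gaining regularity in the vertical direction in order to control the horizontal ones goes back to Capogna \cite{Cap}. The main new step for Theorem \ref{B} is a Poincar\'e-type inequality along the orbits of a translation, weighted by the linearized kernel. It lets each scale absorb its own localization error, whatever the order of the linearized operator.

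Section \ref{S2} fixes notation and recalls what we need from \cite{FZ}. Sections \ref{S3}, \ref{S4} and \ref{S5} prove Theorems \ref{A}, \ref{B} and \ref{C}, respectively.

\section{Preliminaries}\label{S2}

Points are written $x=(z,\tau)\in\mathbb R^{2n}\times\mathbb R$, with
\[
(z,\tau)(z',\tau')=\Big(z+z',\ \tau+\tau'+\tfrac12\sum_{i=1}^n(z_iz'_{n+i}-z_{n+i}z_i')\Big).
\]
We set $|x|=(|z|^4+\tau^2)^{1/4}$, $\delta_rx=(rz,r^2\tau)$, $d(x,y)=|y^{-1}x|$ and $B_r=B_r(0)$. The metric $d$ and Lebesgue measure are left invariant, and $a^m=ma$ for integers $m$.

Let $x\in\overline B_3$ and $\|a\|\le1$. Since $\|x^{-1}ax\|\le C\|a\|$ and $|(z,\tau)|^2=\big||z|^2+i\tau\big|$, we have for all $y$
\begin{equation}\label{geo}
d(ax,x)\le C\|a\|^{1/2},\qquad|d(ax,y)^2-d(x,y)^2|\le C\|a\|(1+d(x,y)).
\end{equation}
Also $\|yx^{-1}\|\le C\|x-y\|\le Cd(x,y)$ for $x,y\in\overline B_3$.

Constants $c,C>0$, including those in exponents, depend only on $n,p,q,s,\alpha$ unless we say otherwise. From \eqref{pq},
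\begin{equation}\label{growth}
c\lambda^{p-1}g(t)\le g(\lambda t)\le C\lambda^{q-1}g(t)\qquad(\lambda\ge1,\ t>0).
\end{equation}
Throughout we abbreviate
\[
d=d(x,y),\qquad v=u(x)-u(y),\qquad J(v,d)=g(v/d^s)\,d^{-Q-s}.
\]
As in \cite{FZ}, a \emph{weak solution} is a function $u$ with $G(|u|)\in L^1(\Omega)$, finite tails and finite energy $\int_\Omega\int_{\Hn}G(|v|/d^s)d^{-Q}\,dy\,dx$, such that
\[
\iint J(v,d)(\phi(x)-\phi(y))\,dx\,dy=0
\]
for every finite-energy $\phi$ compactly supported in $\Omega$.

The function $(u(x_0\delta_rx)-k)/\mu$ solves the equation with $g$ replaced by $g(\mu t/r^s)/g(\mu/r^s)$. This new nonlinearity equals $1$ at $t=1$, and it inherits \eqref{pq} or \eqref{Lie}. Under this rescaling, integrals $\int|J(v,d)|\,dy$ are multiplied by $r^s/g(\mu/r^s)$.

\begin{lemma}[{\cite[Theorems 1.1, 1.2 and Proposition 3.1]{FZ}}]\label{known}
Assume \eqref{pq}. Weak solutions are locally bounded and satisfy \eqref{osc} with some exponent $\alpha_0=\alpha_0(n,p,q,s)>0$. If $B=B_4(x_0)\subset\Omega$, then
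\[
\int_{B_2(x_0)}\int_{B_2(x_0)}G\Big(\frac{|v|}{d^s}\Big)\frac{dx\,dy}{d^Q}\le C\int_BG(|u|)\,dx+C\|u\|_{L^1(B)}\Tail(u;x_0,4).
\]
\end{lemma}

For a fixed $a\in\Hn$ put
\[
w(x)=u(ax)-u(x),\qquad D(x,y)=J(u(ax)-u(ay),d)-J(v,d).
\]
The function $D$ is antisymmetric and has the sign of $w(x)-w(y)$. Let $\chi_\rho(d)=\min\{1,(d-\rho)_+/(15\rho)\}$ and $F_\rho(x)=\int\chi_\rho(d)D(x,y)\,dy$. Since $u(a\,\cdot)$ is a solution in $a^{-1}\Omega$, every test function supported in $\Omega\cap a^{-1}\Omega$ satisfies
\begin{equation}\label{diff}
\iint(1-\chi_\rho(d))D(x,y)(\phi(x)-\phi(y))\,dx\,dy+2\int F_\rho\phi\,dx=0 .
\end{equation}
A change of variables gives
\begin{equation}\label{far}
F_\rho(x)=\int\Big[\chi_\rho(d(ax,y))J\big(u(ax)-u(y),d(ax,y)\big)-\chi_\rho(d)J(v,d)\Big]dy .
\end{equation}

We use the iteration lemma \cite[Lemma 1.1]{GG} in the following form. If $f\ge0$ is bounded on $[T,T+1]$ and $f(\sigma)\le\frac12f(\sigma')+C(\sigma'-\sigma)^{-C}$ whenever $\sigma<\sigma'$, then $f(T)\le C'$, where $C'$ depends only on $C$.

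It leads to the localization used in both main proofs. Let $\mathcal A\subset\Hn$ be compact. Let $\mathcal Q(x,a)\ge0$ be continuous on $\overline B_2\times(\mathcal A\setminus\{0\})$ and tend to $0$ uniformly as $a\to0$. For $1\le\sigma<\sigma'\le2$ define
\begin{gather*}
\ell=\sigma'-\sigma,\qquad\Psi(x)=1+\min\{3,6(|x|-\sigma)_+/\ell\},\\
N(\sigma)=\max_{|x|\le\sigma,\,a}\mathcal Q(x,a),\qquad N=\max_{|x|\le\sigma',\,a}\frac{\mathcal Q(x,a)}{\Psi(x)} .
\end{gather*}
Since $N(\sigma)\le N$, the iteration lemma gives the following.

\begin{lemma}\label{loc}
Suppose that for some $C_*$, independent of $\sigma$ and $\sigma'$, the inequalities
\begin{equation}\label{large}
N>\tfrac12N(\sigma')\quad\text{and}\quad N>C_*\ell^{-C_*}
\end{equation}
never hold together. Then $N(1)$ is bounded in terms of $C_*$ only.
\end{lemma}

Under \eqref{large} we have $\mathcal Q\le2N$ for $|x|\le\sigma'$. A point $x_0$ where $N$ is attained then has $\Psi(x_0)<2$, so $|x_0|<\sigma+\ell/2$.

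\section{Sharp H\"older regularity}\label{S3}

The following proposition says that a strictly concave bound on the increments of $u$, valid in a large ball, cannot be attained at the centre. Let $\gamma(t)=(te,0)$ with $|e|=1$, or $\gamma(t)=(0,\pm t)$, and take $a=\gamma(1)$.

\begin{proposition}\label{P}
Assume \eqref{pq} and $g(1)=1$, and let $\beta,\kappa\in(0,1)$. There is an $L_0=L_0(n,p,q,s,\beta,\kappa)$ with the following property. Let $A,L\ge L_0$, $\rho=A^L$ and $R=\rho^L$. Let $\varphi\in C^2[\frac12,\frac32]$ satisfy $\varphi(1)=1$, $1/A\le\varphi'(1)\le1$ and $\varphi''\le-1/A$. Let $u$ be a weak solution in $B_{4R}$ such that, for every $x\in B_{2R}$:
\begin{itemize}
\item[(i)] $|v|\le A\max\{d^\beta,d\}$ for $y\in B_{4R}$, and
\[
\int_{B_2(x)}\int_{B_2(x)}|J(u(y)-u(y'),d(y,y'))|\,d(y,y')\,dy\,dy'\le A;
\]
\item[(ii)] $u(x\gamma(t))-u(x)\le\varphi(t)+1/\rho$ for $t\in[\frac12,\frac32]$, and $|u(ax)-u(xa)|\le1/\rho$;
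\item[(iii)] $F_\rho(x)\ge-\rho^{-\kappa}$ if $w(x)\ge\frac12$.
\end{itemize}
Then $w(0)<1$.
\end{proposition}

\begin{proof}
Here constants may depend on $\beta$, but not on $A$ or $L$. Put $\epsilon=A^{-2}\ge1/\rho$.

\emph{Step 1.} We claim that for each $x\in B_R$ with $w(x)\ge1-\epsilon$ there is a ball $Y_x\subset B_1(x)$ of radius $A^{-C}$ with
\begin{equation}\label{gain}
D(x,y)\ge A^{-C}\quad\text{and}\quad w(y)\le1-\epsilon\qquad\text{for }y\in Y_x .
\end{equation}
Let $b=\varphi'(1)$ and $y_t=x\gamma(t)$ for $0<t\le\frac12$. Since $xa=y_t\gamma(1-t)$ and $y_ta=x\gamma(1+t)$, (ii) gives
\begin{align*}
u(y_t)-u(x)&\ge1-\varphi(1-t)-3\epsilon\ge bt+\frac{t^2}{2A}-3\epsilon,\\
u(ay_t)-u(ax)&\le\varphi(1+t)-1+3\epsilon\le bt-\frac{t^2}{2A}+3\epsilon .
\end{align*}
We have $d(x,y_t)=t^{1/i}$ with $i\in\{1,2\}$. Put $k(t)=bt^{1-s/i}$. By \eqref{growth} there is a $t_0=t_0(p,q,s)\in(0,\frac14)$ with $g(k(\frac12))\ge2g(k(t_0))$.

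Let $\delta=t_0/(16A)$. The interval $[k(t_0),k(\frac12)]$ is covered by at most $C/\delta$ intervals $[(1-\delta)k(t),(1+\delta)k(t)]$ with $t\in[t_0,\frac12]$. For one of these values of $t$,
\[
g((1+\delta)k(t))-g((1-\delta)k(t))\ge c\,\delta\,g(k(t_0))\ge A^{-C}.
\]
Take $Y_x=B_{A^{-C}}(y_t)$ with $C$ large. By (i), for $y\in Y_x$,
\[
u(y)-u(x)\ge bt+\frac{t^2}{4A},\qquad u(ay)-u(ax)\le bt-\frac{t^2}{4A},\qquad|d^st^{-s/i}-1|\le\delta .
\]
Since $t^2/(4A)\ge4\delta bt$, the first increment divided by $d^s$ is at least $(1+\delta)k(t)$, and the second divided by $d^s$ is at most $(1-\delta)k(t)$. This bounds $D(x,y)$ from below. Finally $w(x)\le1+2\epsilon$ by (ii), so $w(y)\le w(x)-t_0^2/(2A)\le1-\epsilon$.

\emph{Step 2.} Let $m=4Q+4$, and for $0\le j\le m$ set
\[
k_j=1-\epsilon+\frac{j\epsilon}{2m},\qquad R_j=R\Big(1-\frac j{2m}\Big),\qquad E_j=\{w>k_j\}\cap B_{R_j}.
\]
For $1\le j<m$, test \eqref{diff} with $\phi=f\eta$. Here $f=\min\{1,(w-k_j)_+/(k_{j+1}-k_j)\}$, and $\eta$ is a $(C/R)$-Lipschitz cut-off between $B_{R_{j+1}}$ and $B_{R_j}$. If $f(x)\ge f(y)$, then
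\[
D(x,y)(\phi(x)-\phi(y))\ge D(x,y)(f(x)-f(y))\eta(x)-CR^{-1}f(y)|D(x,y)|\,d .
\]
The first term on the right is nonnegative. By \eqref{gain}, its total contribution is at least $A^{-C}\int\phi$. For large $L$ this absorbs the term controlled by (iii). With $H=\{w>k_j\}\cap B_{R_j+16\rho}$ we obtain
\[
A^{-C}|E_{j+1}|\le\frac CR\iint_{H\times H,\ d<16\rho}|D(x,y)|\,d\ dx\,dy .
\]

By (i), the pairs with $d\ge1$ contribute at most $\rho^C|H|\le\rho^C|E_{j-1}|$ to the integral. For the other pairs, take a maximal $1$-separated set $\{x_i\}\subset H$. Each product $B_2(x_i)\times B_2(x_i)$ contributes at most $2A$, by (i) at $x_i$ and $ax_i$. The balls $B_{A^{-C}}(x_i)$ are disjoint and, again by (i), lie in $E_{j-1}$. So there are at most $A^C|E_{j-1}|$ points $x_i$. Altogether, for large $L$,
\[
|E_{j+1}|\le\rho^CR^{-1}|E_{j-1}|\le R^{-1/2}|E_{j-1}| .
\]
Hence $|E_m|\le R^{-m/4}|B_R|\le C/R$. If $w(0)\ge1$, then $E_m$ contains $B_{A^{-C}}$, which is impossible for large $L$.
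\end{proof}

\noindent\textbf{Proof of Theorem \ref{A}.}
We prove \eqref{osc} for every $\alpha\in(s,1]$ with
\[
\nu:=sq-\alpha(q-1)\ge0,
\]
except when $\alpha=1$ and $\nu=0$. After rescaling, $g(1)=1$, $u$ is a solution near $\overline B_4$, $\sup_{B_4}|u|\le1$ and $\Tail(u;0,4)\le C$. It suffices to show that $|u(y)-u(0)|\le C|y|^\alpha$ in $B_1$.

\emph{Step 1. The quotient.} If $\nu>0$, put $\beta=\frac12\min\{\alpha_0,s\}$. The case $\nu=0$ is treated afterwards. By then we know that $u$ is H\"older continuous in $\overline B_3$ with an exponent larger than $s$, and we put $\beta=s$. For $\varepsilon\in(0,1)$ let $\omega(r)=r^\alpha+\varepsilon r^\beta$, and define
\[
\begin{array}{lll}
\omega_h=\omega,&\lambda(r)=\lambda_0&\text{if }\alpha<1,\\[1mm]
\omega_h(r)=\omega(r)-\frac14r^{1+\theta},&\lambda(r)=r^\vartheta&\text{if }\alpha=1,
\end{array}
\qquad\omega_v=\lambda\omega .
\]
The small constants $\lambda_0$, $\theta$ and $\vartheta<\beta/2$ are chosen in Step 4, and the constants in Steps 2 and 3 do not depend on them. No constant depends on $\varepsilon$. We apply Lemma \ref{loc} to the quotients
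\[
\frac{|u(x(re,0))-u(x)|}{\omega_h(r)},\qquad\frac{|u(x(0,\pm r^2))-u(x)|}{\omega_v(r)}\qquad(|e|=1,\ 0<r\le1).
\]
They tend to $0$ with $r$ because $\varepsilon>0$. Since $(z,\tau)=(z,0)(0,\tau)$, the bound $N(1)\le C$ proves the theorem on letting $\varepsilon\to0$. So assume \eqref{large} with $C_*$ large.

\emph{Step 2. Rescaling.} Let $N$ be attained at a point $x_0$ and a length $r$. Replacing $u$ by $-u$ if necessary, the corresponding increment $\mu$ is positive. Put $\Lambda=1$ if this increment is horizontal, and $\Lambda=1/\lambda(r)$ if it is vertical. Then
\[
cN\omega(r)/\Lambda\le\mu\le2,
\]
so $r\to0$ as $N\to\infty$, at a polynomial rate.

Replace $u$ by $u(x_0\delta_r\,\cdot)/\mu$ and rescale $g$ accordingly. The extremal increment becomes $w(0)=1$ with $a=\gamma(1)$. Let $S=\ell/(8r)$. For $x,y\in B_S$, the definition of $N$ and \eqref{growth} give
\begin{equation}\label{in}
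|v|\le C\Lambda\max\{d^\beta,d^\alpha\},\qquad|J(v,d)|\le C\Lambda^{q-1}d^{-Q-\nu}\ \text{ if }d\ge1 .
\end{equation}
For $x\in B_{S/8}$, the integral of $|J(v,d)|$ over $\{|y|\ge S/4\}$ was at most $C\ell^{-C}$ before rescaling. The original $g$ satisfies $g(\mu/r^s)\ge cN^{p-1}(r^{\alpha-s}/\Lambda)^{q-1}$. Therefore
\begin{equation}\label{out}
\int_{|y|\ge S/4}|J(v,d)|\,dy\le E:=C\ell^{-C}N^{1-p}\Lambda^{q-1}r^\nu .
\end{equation}

\emph{Step 3. The hypotheses of Proposition \ref{P}.} Let $\kappa=\frac12$ if $\alpha<1$, and $\kappa=\nu/2$ if $\alpha=1$. Fix $L\ge L_0$ with $L\kappa\ge2$, and with $L(1-\alpha)\ge2$ if $\alpha<1$. Set
\[
\varphi(t)=\frac{\omega_h(rt)}{\omega_h(r)}\quad\text{or}\quad\varphi(t)=\frac{\omega_v(r\sqrt t)}{\omega_v(r)}
\]
in the horizontal and the vertical case, respectively. Take $A=A_0\Lambda^q$ with a large constant $A_0$, except in the horizontal case with $\alpha=1$, where we take $A=r^{-2\theta}$. In that case $\varphi''\le-c\theta r^\theta$, and in all others $\varphi''\le-c$. Thus $\varphi$ is admissible. Suppose for the moment that, with $c$ small,
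\begin{equation}\label{cond}
Rr/\ell\le c/\rho,\qquad E\le c/\rho,\qquad\text{and}\quad\lambda(r)R\le c/\rho\ \text{ in the horizontal case.}
\end{equation}

The first part of (i) follows from \eqref{in}. If $\nu=0$, so does the second, since then $\beta=s$. If $\nu>0$, apply Lemma \ref{known} to $u-u(x)$, whose tail outside $B_4(x)$ is at most $C\Lambda^{q-1}+E$. The inequality $g(b)d^{1-s}\le C(G(b)+G(d^{1-s}))$ then bounds the integral in (i) by $C\Lambda^q\le A$.

For (ii), the definition of $N$ gives
\[
u(x\gamma(t))-u(x)\le\varphi(t)\frac{\Psi(x_0\delta_rx)}{\Psi(x_0)}\le\varphi(t)+CRr/\ell .
\]
Moreover $ax=xa\xi$, where $\xi=0$ in the vertical case and $\xi=(0,\tau)$ with $|\tau|\le2R$ in the horizontal case. In the latter case the bound on the vertical quotient gives $|u(y\xi)-u(y)|\le C\lambda(r)R$. So in both cases
\begin{equation}\label{vert}
|u(y\xi)-u(y)|\le1/\rho\quad\text{for }y\in B_{S/2},
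\end{equation}
and (ii) follows.

If $\alpha=1$, then \eqref{far}, \eqref{in} and \eqref{out} give $|F_\rho|\le C\Lambda^{q-1}\rho^{-\nu}+2E\le\rho^{-\kappa}$, which is (iii). If $\alpha<1$, substitute $y\mapsto y\xi$ in the first term of \eqref{far}. With $d'=d(xa,y)$, so that $|d'-d|\le1$, this yields
\[
F_\rho(x)=\int\big[\chi_\rho(d')J(u(ax)-u(y\xi),d')-\chi_\rho(d)J(v,d)\big]\,dy .
\]
The region $|y|\ge S/2$ contributes at least $-2E$. For $|y|<S/2$ only $d\ge\rho-1$ matters. If $w(x)\ge\frac12$, then $u(ax)-u(y\xi)\ge v+\frac14$ by \eqref{vert}. Also
\[
|v|\,|(d'/d)^s-1|\le C\Lambda\rho^{\alpha-1}\le\tfrac14 .
\]
Hence $(u(ax)-u(y\xi))/d'^s\ge v/d^s$. As $g$ is increasing, the integrand is at least $-C|J(v,d)|/d$. Thus $F_\rho(x)\ge-C\Lambda^{q-1}/\rho-2E\ge-\rho^{-\kappa}$.

\emph{Step 4. Choice of the constants.} It remains to arrange \eqref{cond}. Let $\alpha<1$. In the horizontal case $\rho$ and $R$ do not depend on $\lambda_0$, and we fix $\lambda_0$ so that the third condition holds. Now $\Lambda,\rho,R$ are constants in both cases, and the first two conditions follow from \eqref{large} with $C_*$ large.

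Let $\alpha=1$, so that $0<\nu<1$. Fix $\vartheta$ so small that $\Lambda^{q-1}\rho R\le r^{-\nu/2}$ in the vertical case for small $r$. Then fix $\theta$ so small that $\rho R\le r^{-\min\{\vartheta,\nu\}/2}$ in the horizontal case. Again \eqref{cond} follows from \eqref{large}.

Proposition \ref{P} now gives $w(0)<1$, a contradiction. \qed

\section{Lipschitz regularity}\label{S4}

We first record a consequence of Theorem \ref{A} in which no supremum appears.

\begin{lemma}\label{Cs}
Assume \eqref{pq}, and let $u$ be a weak solution near $\overline B_{4r}(x)$. For $0<d(x,y)\le r$,
\[
g(|v|/d^s)\le Cr^s\int J\big(|u(x)-u(y')|,\max\{d(x,y'),r\}\big)\,dy' .
\]
\end{lemma}

\begin{proof}
By rescaling we may assume that $x=0$, $r=1$, $u(0)=0$, $g(1)=1$, and that the integral equals $1$. Let $2\le\sigma<\sigma'\le3$, $\ell=\sigma'-\sigma$ and $y\in B_\sigma$. By \eqref{growth}, $\Tail(u;y,\ell)\le C\ell^{-C}$ and $\inf_{B_{\delta\ell}(y)}|u|\le C(\delta\ell)^{-C}$ for $\delta\in(0,1)$. Applying \eqref{osc} in $B_\ell(y)$ with $\delta$ small gives
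\[
\sup_{B_\sigma}|u|\le\tfrac12\sup_{B_{\sigma'}}|u|+C\ell^{-C}.
\]
Hence $\sup_{B_2}|u|\le C$, and Theorem \ref{A} yields $|u(y)|\le C|y|^s$ in $\overline B_1$.
\end{proof}

Now assume \eqref{Lie}. Enlarging $[p,q]$, we may suppose $p\le2\le q$. For $b>0$ put
\[
h(b)=g(b)/b,\qquad H(b,d)=J(b,d)/b=h(b/d^s)\,d^{-Q-2s}.
\]
By \eqref{Lie}, $h(\lambda b)/h(b)$ lies between $\lambda^{p-2}$ and $\lambda^{q-2}$. Moreover, for real $b\ne0$,
\begin{equation}\label{lin}
\frac{J(v+b,d)-J(v,d)}b\approx H(|v|+|b|,d),\qquad|\partial_dJ(v,d)|\le\frac{C|J(v,d)|}d,
\end{equation}
where $\approx$ means comparability up to constants.

\medskip
\noindent\textbf{Proof of Theorem \ref{B}.}
We may assume $M>0$. After rescaling, the ball is $B_4$, $\Theta=1$ and $g(1)=1$. Then $\Tail(u;0,4)\le C$ by \eqref{Theta}. Fix
\[
L=\frac{p+1}{p-1}\ge3,\qquad\kappa=\min\Big\{\frac1q,2p-2\Big\},\qquad\theta=\min\Big\{\frac{p-1}{2Lq},\frac\kappa{8q}\Big\}.
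\]
For $\varepsilon\in(0,1)$ let $\varphi(t)=t-\frac14t^{1+\theta}+\varepsilon t^{s/4}$. This function is increasing and concave on $[0,1]$, and
\begin{equation}\label{gap}
\frac{\varphi(mt)}{m\varphi(t)}\le1-c(mt)^\theta\qquad(m\ge2,\ mt\le1).
\end{equation}
We apply Lemma \ref{loc} to $|u(ax)-u(x)|/\varphi(\|a\|)$ for $0<\|a\|\le1$. This quotient tends to $0$ with $a$, by Theorem \ref{A} and \eqref{geo}. A bound $N(1)\le C$ independent of $\varepsilon$ proves the theorem, so assume \eqref{large} with $C_*$ large.

Let $N$ be attained at $(x_0,a)$. Changing the sign of $u$ if necessary, $w(x_0)>0$. Put
\[
t=\|a\|,\qquad\mu=N\varphi(t),\qquad W=w/\mu-\Psi\quad\text{on }\overline B_{\sigma'} .
\]
Then $W\le0=W(x_0)$, $|w|\le2\mu$ and $cNt\le\mu\le2M$. Also $W\le-2$ where $|x|\ge\sigma+\ell/2$. In particular $t\le C/N$, so $t$ is smaller than any prescribed multiple of a power of $\ell$ once $C_*$ is large. We use this without further comment. Set
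\[
r=C_0\sqrt t,\qquad\rho_0=c_0\ell^2,\qquad\epsilon=c_1t^\theta,\qquad\chi=\chi_{\rho_0},
\]
with $C_0$ large and $c_0,c_1$ small. Define
\[
E=\{W>-\epsilon\}\subset B_{\sigma+\ell/2},\qquad V=|W|^{q-1}\one_{\{W\le-2\epsilon\}} .
\]
For $x\in E$ let
\[
\bar d=\max\{d,r\},\qquad K=H(|v|+\mu,\bar d),\qquad\mathcal K(x)=\int K\,dy .
\]

We note two bounds. First, the definition of $N$ and the concavity of $\varphi$ give
\begin{equation}\label{lip}
|v|+\mu\le C\mu\rho/t\qquad\text{if }d\le2\rho,\ r\le\rho\le4\rho_0 .
\end{equation}
Second, where $|u(y)|>2M$ we have $|v|+\mu\approx|u(y)|$ and $d\approx|y|$, while $|v|+\mu\le C$ where $|u(y)|\le1$. So \eqref{Theta} implies
\begin{equation}\label{TK}
\int_{d>\rho}(|v|+\mu)K\,dy\le C\int_{d>\rho}K\,dy\qquad(0\le\rho\le1).
\end{equation}

\emph{Step 1. A Poincar\'e-type inequality along orbits.} Let $\mathfrak m(d)=\max\{\min\{d,1\}^L,t\}^{\theta q}$. We claim that for $x\in E$
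\begin{equation}\label{Poin}
\int\mathfrak m(d)K\,dy\le C\int_{d\le8\rho_0}KV\,dy+C\int\chi(d)K\,dy .
\end{equation}
For $\rho=2^ir\le4\rho_0$ with $i\ge0$, set
\[
A_\rho=\{\rho/2<\bar d\le\rho\},\qquad A'_\rho=\{\rho/4<\bar d\le2\rho\},\qquad\tau=\max\{\rho^L,t\}.
\]
It suffices to prove
\begin{equation}\label{ann}
\int_{A_\rho}K\,dy\le C\tau^{-\theta q}\int_{A'_\rho}KV\,dy+C\rho\int_{A'_\rho}K\,dy .
\end{equation}
Indeed, multiply by $\tau^{\theta q}$ and sum over $\rho$. The last term is absorbed for small $c_0$, except for the part outside the largest $A_\rho$, where $\chi\ge1/15$.

Let $m=\lceil\tau/t\rceil+1$, so that $\tau\le mt\le3\tau$. For $y\in A_\rho$ and $0\le l<m$ put $y_l=a^ly$. By \eqref{geo}, $d(y_l,y)\le C\sqrt\tau\le\rho/4$, so $y_l\in A'_\rho$. The sum $\sum_lw(y_l)$ equals $u(a^my)-u(y)$, which is at most $N\varphi(mt)\Psi(y)$. Hence, by \eqref{gap},
\[
\frac1m\sum_lW(y_l)\le-c\tau^\theta+C\sqrt\tau/\ell\le-\tfrac c2\tau^\theta .
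\]
For small $c_1$, the terms with $W(y_l)>-2\epsilon$ account for at most half of this. Jensen's inequality then gives
\[
\frac1m\sum_lV(y_l)\ge c\tau^{\theta q}.
\]
Along the orbit, $v$ changes by at most $2m\mu$. Put $\Delta=4m\mu$. If $|v|\ge\Delta$ at $y$, or if $\tau=t$, the values of $K$ at the points $y_l$ are therefore comparable. Multiply the last inequality by $K$, integrate, and use the left invariance of the measure. This proves \eqref{ann} when $\tau=t$. In general it bounds the integral of $K$ over $A_\rho\cap\{|v|\ge\Delta\}$.

It remains to treat $A_\rho\cap\{|v|<\Delta\}$ when $\tau=\rho^L>t$. In this case $\rho>r$. Let
\[
k(v)=H(|v|+\mu,\rho),\qquad\Gamma(v)=\int_0^vk(b)\one_{\{|b|\le2\Delta\}}\,db,
\]
so that $k(v)\approx K$ on $A'_\rho$. Replacing $y$ by $ay$ turns $v$ into $v-w(y)$. At each $y\in A_\rho'$, either $w(y)\ge\mu/2$, or $W(y)\le-\frac12$ and $V(y)\ge c$. In both cases
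\[
\Gamma(v)-\Gamma(v-w(y))\ge c\mu K\one_{\{|v|<\Delta\}}-C\mu KV .
\]
Multiply by a cut-off $\psi(y)$ that is a $(C/\rho)$-Lipschitz function of $d$, equals $1$ on $A_\rho$, and is supported in $\{\rho/3\le d\le3\rho/2\}$. By \eqref{geo}, the integral of the left-hand side is
\[
\int\big(\psi(y)-\psi(a^{-1}y)\big)\Gamma(v)\,dy\le\frac{Ct}{\rho^2}\int_{A'_\rho}|\Gamma(v)|\,dy .
\]
By \eqref{lip} and $\Delta\le12\mu\tau/t$,
\[
|\Gamma(v)|\le CJ(\min\{|v|,2\Delta\}+\mu,\rho)\le C\Delta^{p-1}(|v|+\mu)^{2-p}K\le C\frac\mu t\tau^{p-1}\rho^{2-p}K .
\]
Since $\tau^{p-1}\rho^{-p}=\rho$, this proves \eqref{ann}.

\emph{Step 2. The energy inequality.} Let $\zeta=(W+\epsilon)_+$, extended by zero, and test \eqref{diff} with $\phi=\zeta^j$ and $\rho=\rho_0$. The integer $j\ge2$ is chosen in Step 4, and the constants do not depend on it.

By symmetry it is enough to consider pairs with $\phi(x)>\phi(y)$ and $d\le16\rho_0$. For these, $x\in E$ and
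\[
D(x,y)=J(v+\mu Z+\mu P,d)-J(v,d),
\]
where $Z=W(x)-W(y)\in(0,6]$ and $P=\Psi(x)-\Psi(y)$, so that $|P|\le6d/\ell$. If $V(y)>0$, then $\phi(y)=0$ and $Z\ge|W(y)|/2$.

For $d\ge r$, \eqref{lin} gives $D\ge\mu K(cZ^{q-1}-C|P|^{p-1})$. Hence
\[
D(x,y)(\phi(x)-\phi(y))\ge\mu\phi(x)K\big(cV(y)-C(d/\ell)^{p-1}\big).
\]
For $d<r$ we have $|P|\le\epsilon/2$ and $H(|v|+\mu,d)\ge K$. So $D\ge c\mu KV(y)$ if $V(y)>0$. If instead $D<0$, then $Z<|P|$, and therefore
\[
|D|\le C\mu|P|H(|v|+\mu|P|,d),\qquad\phi(x)-\phi(y)\le j\zeta(x)^{j-1}|P| .
\]
Thus, for $d<r$,
\[
D(x,y)(\phi(x)-\phi(y))\ge c\mu\phi(x)KV(y)-Cj\mu\ell^{-q}\zeta(x)^{j-1}d^2H(|v|+\mu d,d).
\]

For the long-range term, note that $u(ax)-u(y)=v+w(x)$, and that $\mu/2\le w(x)\le2\mu$ on $E$. By \eqref{geo}, $|d(ax,y)/d-1|\le Ct\rho_0^{-2}$ for $d>\rho_0/2$. Hence \eqref{far}, \eqref{lin}, \eqref{TK} and $t\le C\mu/N$ give
\[
F_{\rho_0}(x)\ge c\mu\int\chi(d)K\,dy-\frac{C\mu}{N\rho_0^2}\int_{d>\rho_0/2}K\,dy .
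\]

Since $1-\chi\ge\frac12$ for $d\le8\rho_0$, the positive terms in these estimates control the right-hand side of \eqref{Poin}. Two of the negative terms are absorbed by its left-hand side. Indeed, $L\theta q\le(p-1)/2$ implies
\[
(d/\ell)^{p-1}\le Cc_0^{(p-1)/2}\mathfrak m(d)\ \text{ for }d\le16\rho_0,\qquad\mathfrak m(d)\ge\rho_0/2\ \text{ for }d>\rho_0/2,
\]
and $N\rho_0^3$ is large. As $\mathfrak m\ge t^{\theta q}$, we are left with
\begin{equation}\label{en}
t^{\theta q}\int\zeta^j\mathcal K\,dx\le Cj\ell^{-q}\int\zeta^{j-1}\mathcal E\,dx,\qquad\mathcal E(x):=\int_{d<r}d^2H(|v|+\mu d,d)\,dy .
\end{equation}

\emph{Step 3. The smallest scales.} We claim that
\begin{equation}\label{small}
\mathcal E(x)\le Cr^\kappa\mathcal K(x)\quad\text{for }x\in E .
\end{equation}
The integrand of $\mathcal E$ is $d^{2-2s-Q}h(b)$, where $b=(|v|+\mu d)/d^s\ge\mu d^{1-s}$. By Lemma \ref{Cs} and \eqref{TK},
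\[
g(b)\le Cr^s\int(|v|+\mu)K\,dy'\le Cr^s\mathcal K(x).
\]
Where $b\ge\mu r^{-s-1/q}$, this gives $h(b)\le Cr^{2s+1/q}\mathcal K/\mu$. Since $r^2\le C\mu$, these points contribute at most $Cr^{1/q}\mathcal K$.

For the other points we use the part of $\mathcal K$ that comes from $B_r(x)$. By \eqref{lip}, there is a $b'\in[\mu r^{-s},C\mu r^{-1-s}]$ with $h(b')\le Cr^{2s}\mathcal K$. If $b<\mu r^{-s-1/q}$, then
\[
h(b)\le h(b')\max\{(b/b')^{q-2},(b/b')^{p-2}\}\le Cr^{2s}\mathcal K\,\big[r^{-1}+(r^{1+s}d^{1-s})^{p-2}\big].
\]
Integrating against $d^{2-2s-Q}$ over $B_r(x)$ gives $C(r+r^{2p-2})\mathcal K$. This proves \eqref{small}.

\emph{Step 4. Conclusion.} By \eqref{en}, \eqref{small} and $\theta q\le\kappa/8$, we have $\int\zeta^j\mathcal K\le jt^{\kappa/4}\int\zeta^{j-1}\mathcal K$ for $C_*$ large. H\"older's inequality yields
\[
\int\zeta^j\mathcal K\,dx\le(jt^{\kappa/4})^j\int_E\mathcal K\,dx .
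\]
Since $ct\le\mu\le1$ and the tail is bounded, $t^C\le\mathcal K\le t^{-C}$ on $E$. By Theorem \ref{A}, $\zeta\ge\epsilon/2$ on a ball of radius $t^C$ about $x_0$. Therefore
\[
t^{C_1}\le(2jt^{\kappa/4}/\epsilon)^j\le(Cjt^{\kappa/8})^j,
\]
with $C_1$ independent of $j$. Fix $j>8C_1/\kappa$. The inequality is then false for small $t$, that is, for large $C_*$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{D}.}
In $\mathbb R^n$, Lemma \ref{known} follows from the boundedness, H\"older and Caccioppoli estimates of \cite{BKO}, and \eqref{geo} is immediate. In Section \ref{S3}, omit the vertical quotient and take $\xi=0$. Section \ref{S4} is unchanged. \qed

\section{Optimality}\label{S5}

\noindent\textbf{Proof of Theorem \ref{C}.}
We let $g$ rise very steeply near certain large values, and we choose exterior data that make the equation evaluate $g$ exactly there.

\emph{Step 1. The nonlinearity.} Let $T_j=T^j$ and $\epsilon_j=2^{-j^2}$ for $j\ge1$. If $T$ is large, there is a smooth function $P:(0,\infty)\to[p,q]$ with
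\[
P=q\ \text{on }(0,1],\quad P(T_j)=p,\quad P((1+\epsilon_j)T_j)=q,\quad tP'(t)\ge-\tfrac12p(p-1).
\]
Put $G(t)=\exp\int_1^tP(b)\,db/b$ and $g=G'=PG/t$. Then \eqref{pq} holds and $tg'/g\ge(p-1)/2$. Moreover
\begin{equation}\label{jump}
g(t)=qt^{q-1}\ \text{on }(0,1],\qquad g((1+\epsilon_j)T_j)\ge\frac qp\,g(T_j).
\end{equation}
From now on constants may depend on $g$.

\emph{Step 2. The solutions.} The map $\iota(z,\tau)=(-z,\tau)$ is an isometry. Let $x_\sigma=(\sigma e_1,0)$, and let $S\subset\{2<|y|<4\}$ be a ball about $x_3$ so small that
\[
d_1:=d(x_\sigma,y)\le|y|-\sigma/2,\qquad d_2:=d(x_\sigma,\iota y)\ge|y|+\sigma/2
\]
for $y\in S$ and all small $\sigma>0$.

Choose disjoint measurable sets $S_j\subset S$ with $\sum|S_j|G(T_j)<\infty$ and $\sum|S_j|g(T_j)\le1$. Outside $B_1$ prescribe $u=T_j|y|^s$ on $S_j$, $u=-T_j|y|^s$ on $\iota S_j$, and $u=0$ elsewhere. In $B_1$ let $u$ minimize $\iint G(|v|/d^s)d^{-Q}$ over the pairs with at least one point in $B_1$. The minimizer exists by the direct method and is a weak solution. It is unique by strict convexity, so $u\circ\iota=-u$.

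If $x\in B_1$ and $u(x)>k\ge1$, then $\int_{\Hn\setminus B_1}J(v,d)\,dy\ge cg(k)-C$. Testing the Euler--Lagrange equation with $(u-k)_+\one_{B_1}$ therefore shows that $|u|\le C_0$ in $B_1$, with $C_0$ independent of the sets $S_j$.

Suppose that $|v|\le Ld^\alpha$ in some ball $B_\varrho$, where $sq/(q-1)<\alpha\le1$. Let $I_j(x)$ be the integral of $J(v,d)$ over $S_j\cup\iota S_j$, and let $I(x)$ be the integral over the complement of all these sets. By \eqref{jump}, $|J(v,d)|\le Cd^{-Q+\alpha(q-1)-sq}$ for small $d$, and this is integrable. So $I$ and $\sum I_j$ are continuous near $0$, and $I+\sum I_j=0$ holds there pointwise. By symmetry, $I(0)=I_j(0)=0$.

To compare $I(x_\sigma)$ with $I(0)$, split the integrals at $|y|=\sigma^\vartheta$ with $\vartheta>0$ small. The inner parts are $O(\sigma^{\vartheta(\alpha(q-1)-sq)})$. In the outer parts the arguments of $g$ stay bounded, and $g$ is H\"older continuous on bounded sets, so these parts differ by $O(\sigma^{c-C\vartheta})$. Hence, for some $\kappa\in(0,1)$ and all small $\sigma$,
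\begin{equation}\label{I}
\Big|\sum_jI_j(x_\sigma)\Big|\le C(L,\varrho)\,\sigma^\kappa .
\end{equation}
On the other hand,
\[
-I_j(x_\sigma)=\int_{S_j}\big[J(T_j|y|^s-u(x_\sigma),d_1)-J(T_j|y|^s+u(x_\sigma),d_2)\big]\,dy .
\]
There is a small $c_1>0$ with the following property. If $|u(x_\sigma)|\le c_1T_j\sigma$, the argument of $g$ is at least $(1+c_1\sigma)T_j$ in the first term and at most $T_j$ in the second. In that case \eqref{jump} gives
\begin{equation}\label{Ij}
-I_j(x_\sigma)\ge0,\qquad\text{and}\qquad-I_j(x_\sigma)\ge c|S_j|g(T_j)\ \text{ if }c_1\sigma\ge\epsilon_j .
\end{equation}

\emph{Step 3. Proof of (a).} We may assume $\alpha\le1$. For large $j$, take $|S_j|=1/g(T_j)$ and let all the other sets be empty. Each of the resulting solutions is bounded, and their suprema in $B_1$ and their tails are bounded independently of $j$. If \eqref{osc} held, $L$ and $\varrho$ could be chosen independently of $j$. Take $\sigma=C_0/(c_1T_j)$. Then \eqref{Ij} applies for large $j$, and \eqref{I} gives $c\le CT_j^{-\kappa}$. This is false for large $j$.

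\emph{Step 4. Proof of (b).} Take $|S_j|=c\,2^{-j}/G(T_j)$ for all $j$, and suppose that $u$ is Lipschitz near $0$. Then $|u(x_\sigma)|\le L\sigma$, so \eqref{Ij} applies to every index $i$ with $c_1T_i\ge L$. The finitely many other terms $I_i(x_\sigma)$ are $O(\sigma)$, because $g$ is smooth. With $\sigma=\epsilon_j/c_1$, \eqref{I} and \eqref{Ij} give
\[
c\,(2T)^{-j}\le C\,2^{-\kappa j^2},
\]
which is false for large $j$. \qed

\end{document}
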